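\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\HS}{\mathfrak S_2}
\newcommand{\px}{\partial_x}

\title[The KPBI equation at the critical regularity]{On the well-posedness for the Kadomtsev-Petviashvili-Burgers I equation at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kadomtsev-Petviashvili-Burgers I equation (KPBI) is globally well-posed in the critical space $H^{-1/2,0}(\R^2)$, for data of any size and with an analytic flow map. For every $s<-\frac12$ we prove norm inflation in $H^{s,0}(\R^2)$ at every initial datum, so that the result is sharp even if the flow map is only required to be continuous.
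\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the low regularity Cauchy problem for the Kadomtsev-Petviashvili-Burgers I (KPBI) equation
\begin{equation}\label{KPB}
\left\{\begin{array}{l}
(\partial_tu+u_{xxx}-u_{xx}+uu_x)_x-u_{yy}=0,\\
u(0,x,y)=\phi(x,y),
\end{array}\right.
\end{equation}
for a real function $u$ on $\R_+\times\R^2$. The opposite sign in front of $u_{yy}$ gives the KPBII equation. These equations describe weakly transverse long waves which are damped along their main direction of propagation (see \cite{Leblond}). Without the damping, \eqref{KPB} is the KPI equation
\begin{equation}\label{KP}
(\partial_tu+u_{xxx}+uu_x)_x-u_{yy}=0,
\end{equation}
whose scaling leaves the space $\dot H^{-1/2,0}(\R^2)$ invariant.

Molinet and Ribaud \cite{MR} solved \eqref{KPB} globally in $H^{s,0}$ for $s>0$, and Kojok \cite{Kojok0} treated small data in $L^2$. Darwich \cite{Darwich} proved global well-posedness for $s>-\frac12$, and showed that the flow map is not $C^2$ for $s<-\frac12$. Kojok \cite{Kojok} had obtained the same two results for KPBII. To our knowledge these are the best results available. They leave open the case $s=-\frac12$, and the existence of a merely continuous flow for $s<-\frac12$. For the KdV-Burgers equation, the corresponding questions were answered by Molinet and Vento \cite{MV}.

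Without damping, the critical space was reached for KPII by Hadac, Herr and Koch \cite{HHK}. The KPI equation has three-wave resonances, and its flow map is not $C^2$ in any inhomogeneous space $H^{s_1,s_2}$ \cite{MST}; it is globally well-posed in the energy space \cite{IKT}. Carles \cite{Carles} recently proved norm inflation for both undamped equations in $H^{s,0}$ for $s<-1$.

In this paper we answer both questions for KPBI. We prove global well-posedness in $H^{-1/2,0}$, and norm inflation in $H^{s,0}$ for all $s<-\frac12$. The same method gives the endpoint for KPBII, and a global analytic flow for KPI on a small ball of $\dot H^{-1/2,0}$.

The trilinear estimate of \cite{IKT}, on which \cite{Darwich} relies, leaves no room to sum the dyadic pieces when $s=-\frac12$. We therefore do not use Bourgain spaces. We remove the term $uu_x$ by a change of unknown, given by the scattering operator of the Lax pair of KPI \cite{Dryuma,Manakov,Zhou}. The main new ingredient is that this change of unknown is an analytic local diffeomorphism of $\dot H^{-1/2,0}$. This follows from a Hilbert-Schmidt bound for the Dyson series of $i\partial_y+\px^2+u$. Schatten bounds for this series with potentials in Lebesgue spaces were proved by Frank, Lewin, Lieb and Seiringer \cite{FLLS}, and bounds in the operator norm for potentials in $L^2_y\dot H^{-1/2}_x$ appear in the recent work of Hadama \cite{Hadama}. Our proof uses the bisection argument of Christ and Kiselev \cite{CK} and the idea of Lyons' extension theorem \cite{Lyons}. For an earlier use of a scattering transform at a critical regularity, see Nachman, Regev and Tataru \cite{NRT}.

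The plan is the following. Section \ref{Not} contains the notations and the statements. Section \ref{Lin} gives the linear estimates and the $L^2$ theory. In Section \ref{Mult} we estimate the Dyson series and construct the change of unknown. Well-posedness is proved in Section \ref{Well} and norm inflation in Section \ref{Ill}. Section \ref{Other} deals with KPI and KPBII.

\section{Notations and main results}\label{Not}

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The Fourier transform is $\hat u(\xi,\eta)=\int e^{-i(x\xi+y\eta)}u\,dxdy$, and $\tilde u(\xi,y)$ is the transform in $x$ alone. We set $\tau_hu(x,y)=u(x-h,y)$, $\cH=\dot H^{-1/2,0}(\R^2)$ and
\[
\|u\|_{H^{s,0}}=\|\langle D_x\rangle^su\|_{L^2},\qquad \|u\|_{\cH}=\||D_x|^{-1/2}u\|_{L^2}.
\]
These spaces consist of real functions, and $\cH_{\mathbb C}$ is the complexification of $\cH$. Analytic means real-analytic. We denote by $L^p_T$ the space $L^p((0,T)\times\R^2)$.

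The function $6u(t,x,\sqrt3y)$ solves \eqref{KPB} if and only if
\begin{equation}\label{eq}
\partial_tu=Lu+u_{xx}-3\px(u^2),\qquad L=-\px^3+3\px^{-1}\partial_y^2,
\end{equation}
and we work with this normalization. The symbol of $L$ is $iP$, where $P(\xi,\eta)=\xi^3+3\eta^2/\xi$. Let
\[
U(t)=e^{tL},\qquad W(t)=U(t)e^{t\px^2},\qquad \cI F(t)=\int_0^tW(t-t')F(t')\,dt'.
\]
Evolution equations are always understood in Duhamel form. For \eqref{eq} this is
\begin{equation}\label{Duh}
u(t)=W(t-t_0)u(t_0)-3\int_{t_0}^tW(t-t')\px(u^2(t'))\,dt'.
\end{equation}
We use the following spaces, each normed by the sum of the norms appearing in its definition:
\begin{align*}
X_T&=C([0,T];H^{-1/2,0})\cap L^2(0,T;H^{1/2,0}),\\
Z_T&=\{z\in C([0,T];\cH):\ z_x\in L^2(0,T;\cH)\},\\
Y_T&=\{u\in L^4_T:\ u_x\in L^2_T\},\qquad E_T=C([0,T];L^2)\cap Y_T.
\end{align*}
Note that $\|z\|_{X_T}\lesssim\|z\|_{Z_T}$ for $T\le1$.

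\begin{definition}\label{sol}
A function $u\in C([0,T];H^{-1/2,0})$ is a solution of \eqref{eq} if, for every $t_0\in(0,T)$, it belongs to $L^4((t_0,T)\times\R^2)$ and satisfies \eqref{Duh} for $t\in[t_0,T]$. A global solution is a solution for every $T$.
\end{definition}

Our results are the following.

\begin{theorem}\label{Th1}
For every $\phi\in H^{-1/2,0}$, equation \eqref{eq} has a global solution $u$ with $u(0)=\phi$, which is unique on every interval $[0,T]$. It satisfies \eqref{Duh} with $t_0=0$, and it belongs to $C((0,\infty);H^{m,0})$ for all $m$. For every $T>0$, the map $\phi\mapsto u$ is analytic from $H^{-1/2,0}$ to $X_T$.
\end{theorem}

\begin{theorem}\label{Th2}
Let $s<-\frac12$ and $\phi\in H^{s,0}$. There exist data $\phi_n\in H^\infty(\R^2)$ and positive times $t_n\to0$ such that the corresponding solutions $u_n$ of \eqref{eq} satisfy
\[
\|\phi_n-\phi\|_{H^{s,0}}\to0,\qquad \|u_n(t_n)\|_{H^{s,0}}\to\infty .
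\]
\end{theorem}

\begin{rem}
Together with the result of \cite{Darwich} for $s>-\frac12$, these theorems show that KPBI is well-posed in $H^{s,0}(\R^2)$ if and only if $s\ge-\frac12$.
\end{rem}

\begin{rem}
The $L^4$ condition in Definition \ref{sol} gives a meaning to $u^2$, and it involves no bound as $t_0\to0$. In Theorem \ref{Th2} the inflation takes place at times tending to zero. We make no claim at a fixed positive time.
\end{rem}

\begin{theorem}\label{Th3}
\emph{(a)} There exist a ball $B_0$ of $\cH$ centered at $0$ and an analytic map $\Gamma_0:B_0\to C_b(\R_+;\cH)$ with the following property. Every solution of the KPI equation $\partial_tu=Lu-3\px(u^2)$ on an interval $[0,T]$, with $u(0)=\phi\in B_0$ and $u,u_x\in L^4_T$, coincides with $\Gamma_0(\phi)$.

\emph{(b)} Theorem \ref{Th1} also holds for the KPBII equation.
\end{theorem}

\begin{rem}
If $\hat\phi\in C_0^\infty(\{\xi\ne0\})$, then KPI has a global solution with $u,u_x\in C(\R;H^1)\subset C(\R;L^4)$, by \cite{IKT}. Thus $\Gamma_0$ is the unique continuous extension of the smooth KPI flow. This is compatible with \cite{MST}, since the norm of $H^{s_1,s_2}$ does not control that of $\cH$ at low frequencies.
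\end{rem}

The proof of Theorem \ref{Th1} has two steps.

\noindent\textbf{Step 1.} We construct an analytic local diffeomorphism $\Phi$ of $\cH$ which commutes with the translations $\tau_h$ and transforms KPI into its linear part.

\noindent\textbf{Step 2.} If $w$ is a small solution of \eqref{eq}, then $z=\Phi(w)$ satisfies
\[
\partial_tz=Lz+z_{xx}-d^2\Phi(w)[w_x,w_x].
\]
The last term is bounded in $L^1_t\cH$ by the dissipation alone, so this equation can be solved by contraction in $Z_T$. The low frequencies of a large datum enter as a forcing term.

\section{Linear estimates}\label{Lin}

The constants in this section do not depend on $T$.

\subsection{Estimates for the free term}

\begin{proposition}\label{free}
Let $v(t)=W(t)\phi$. Then
\begin{equation}\label{free1}
\|v\|_{E_T}\lesssim\|\phi\|_{L^2},\qquad \|v\|_{Z_T}\le2\|\phi\|_{\cH}.
\end{equation}
If $\hat\phi$ is supported in $\{|\xi|\le\Lambda\}$, then
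\begin{equation}\label{free2}
\|v\|_{L^4_tL^\infty_{x,y}}+\|v_x\|_{L^4_tL^\infty_{x,y}}\le C_\Lambda\|\phi\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
Except for the $L^4$ bound, \eqref{free1} follows from Plancherel's theorem and $\int_0^\infty\xi^2e^{-2t\xi^2}dt=\frac12$. For both KP equations, Saut \cite{Saut} proved that $\|U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-1}$. By interpolation, and since the heat flow is a contraction on $L^4$,
\begin{equation}\label{disp}
\|U(t)e^{a\px^2}\|_{L^{4/3}\to L^4}\lesssim|t|^{-1/2},\qquad a\ge0.
\end{equation}
As $W(t)W(t')^*=U(t-t')e^{(t+t')\px^2}$, the $L^4$ bound follows from the $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality.

For fixed $\xi$ we have $\tilde v(t,\xi,\cdot)=e^{it\xi^3-t\xi^2}e^{-3it\xi^{-1}\partial_y^2}\tilde\phi(\xi,\cdot)$. The one-dimensional Strichartz estimate gives
\[
\|\tilde v(\cdot,\xi,\cdot)\|_{L^4_tL^\infty_y}\lesssim|\xi|^{1/4}\|\tilde\phi(\xi,\cdot)\|_{L^2_y}.
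\]
Integrating over $|\xi|\le\Lambda$, for $v$ and for $v_x$, we get \eqref{free2}.
\end{proof}

\subsection{Estimates for the forcing term}

\begin{proposition}\label{forcing}
We have
\begin{equation}\label{for1}
\|\cI F\|_{E_T}\lesssim\|F\|_{L^{4/3}_T},\qquad \|\cI F\|_{Z_T}\le2\|F\|_{L^1(0,T;\cH)}.
\end{equation}
If $\phi\in L^2$ and $F\in L^{4/3}_T$, then $u=W\phi+\cI F$ satisfies
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|u_x\|_{L^2}^2=\|\phi\|_{L^2}^2+2\int_0^t\!\!\int uF.
\end{equation}
If $G\in L^2_T$, then $\cI\px G\in C([0,T];L^2)\cap L^2(0,T;H^{1,0})$.
\end{proposition}

\begin{proof}
The second bound in \eqref{for1} follows from \eqref{free1} and Minkowski's inequality. By \eqref{disp} and the Hardy-Littlewood-Sobolev inequality, $\|\cI F\|_{L^4_T}\lesssim\|F\|_{L^{4/3}_T}$. For test functions, \eqref{energy} is immediate on the Fourier side, and it gives the rest of the first bound. For $F=\px G$ it gives the last statement, after an integration by parts. We conclude by density.
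\end{proof}

\subsection{Data in $L^2$}

The existence of global solutions for $L^2$ data is contained in \cite{Darwich}. We need it in the space $E_T$, where the proof is short. By H\"older's inequality,
\begin{equation}\label{bil}
\|\px(ab)\|_{L^{4/3}_T}\le\|a\|_{Y_T}\|b\|_{Y_T}.
\end{equation}
Given $a\in Y_T$, divide $[0,T]$ into intervals on which the $Y$ norm of $a$ is small. By \eqref{for1} and \eqref{bil}, the linear equation $r=W\phi+\cI(\px(ar)+F)$ then has a unique solution in $E_T$, and
\begin{equation}\label{stab}
\|r\|_{E_T}\le C(\|a\|_{Y_T})\big(\|\phi\|_{L^2}+\|F\|_{L^{4/3}_T}\big).
\end{equation}

\begin{proposition}\label{L2}
For $\phi\in L^2$ and $T>0$, the equation $u=W\phi-3\cI\px(u^2)$ has a unique solution $u=\Gamma(\phi)$ in $E_T$, and $\|u\|_{E_T}\le C(\|\phi\|_{L^2})$. The map $\Gamma:L^2\to E_T$ is analytic. If $\phi\in H^{m,0}$ with $m\in\mathbb N$, then $\px^ju\in E_T$ for $j\le m$.
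\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{stab}. Local existence follows from \eqref{for1} and \eqref{bil} by contraction, on an interval where the $Y$ norm of $W\phi$ is small.

Since $\iint u^2u_x=0$, identity \eqref{energy} bounds $\|u(t)\|_{L^2}$ and $\|u_x\|_{L^2_T}$ by $\|\phi\|_{L^2}$. On a time interval $I$ we have
\[
\|u\|_{L^4(I\times\R^2)}\lesssim\|\phi\|_{L^2}+\|u_x\|_{L^2(I\times\R^2)}\|u\|_{L^4(I\times\R^2)}.
\]
Dividing the interval of existence into $O(1+\|\phi\|_{L^2}^2)$ pieces, we obtain the bound in $E_T$. By \eqref{for1}, $u$ therefore has a limit in $L^2$ at the end of any bounded interval of existence, so it is global.

Analyticity follows from \eqref{stab} and the implicit function theorem. Finally, if $\phi\in H^{m,0}$, then $h\mapsto\tau_h\phi$ is $C^m$ with values in $L^2$. Hence $h\mapsto\Gamma(\tau_h\phi)=\tau_hu$ is $C^m$ with values in $E_T$.
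\end{proof}

\section{Bilinear and multilinear estimates}\label{Mult}

Let $\HS$ be the space of Hilbert-Schmidt operators on $L^2(\R_x)$, and let $\mathcal N=\mathcal S(\R^2)\cap\cH_{\mathbb C}$, which is dense in $\cH_{\mathbb C}$. For $u\in\mathcal N$ and an interval $I\subset\R$, define the bounded operators
\begin{gather*}
A_u(y)=e^{-iy\px^2}\,u(\cdot,y)\,e^{iy\px^2},\\
D_n(u;I)=\int_{y_1<\dots<y_n,\ y_j\in I}A_u(y_n)\cdots A_u(y_1)\,dy_1\cdots dy_n .
\end{gather*}
The integrals converge strongly. We write $D_n(u)=D_n(u;\R)$ and $\omega(I)=\|\mathbf 1_I(y)u\|_{\cH}^2$. Note that $\omega$ is a finite measure without atoms.

\subsection{The linear term}

In the Fourier variables, the operator $\cA u=D_1(u)$ has the kernel
\begin{equation}\label{kernel}
(\cA u)(k,l)=\frac1{2\pi}\hat u(k-l,l^2-k^2).
\end{equation}
The map $(k,l)\mapsto(k-l,l^2-k^2)$ is a bijection from $\{k\ne l\}$ onto $\{\xi\neq0\}$, with Jacobian $2|\xi|$. Hence $\sqrt2\cA$ extends to a unitary map from $\cH_{\mathbb C}$ onto $\HS$; compare the bilinear identity of Ozawa and Tsutsumi \cite{OT}. Since
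\begin{equation}\label{sym}
P(k-l,l^2-k^2)=4(k^3-l^3),
\end{equation}
$\cA$ transforms $L$ into the multiplication of kernels by $4i(k^3-l^3)$.

We also need the Weyl representation (see \cite{Folland}). For $\alpha=(p,q)\in\R^2$ let $\rho(\alpha)f(x)=e^{ipx+ipq/2}f(x+q)$, and let $\rho(F)=\int F(\alpha)\rho(\alpha)d\alpha$. With $\alpha_1\wedge\alpha_2=p_1q_2-p_2q_1$, we have
\begin{equation}\label{weyl}
\rho(\alpha_2)\rho(\alpha_1)=e^{\frac i2\alpha_1\wedge\alpha_2}\rho(\alpha_1+\alpha_2),\qquad \|\rho(F)\|_{\HS}=\sqrt{2\pi}\,\|F\|_{L^2}.
\end{equation}
Put $\sigma(\alpha)=q/(2p)$. Since $e^{-iy\px^2}e^{i\xi x}e^{iy\px^2}=\rho(\xi,2\xi y)$, we get
\begin{equation}\label{Fu}
D_1(u;I)=\rho(\mathbf 1_{\sigma\in I}F_u),\qquad F_u(\xi,2\xi y)=\frac{\tilde u(\xi,y)}{4\pi|\xi|}.
\end{equation}
Here $F_u\in L^1\cap L^2$ and $4\pi\|\mathbf 1_{\sigma\in I}F_u\|_{L^2}^2=\omega(I)$.

\subsection{The bilinear term}

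For $F_1,F_2,F_3\in L^1\cap L^2(\R^2)$, consider the absolutely convergent integral
\[
T(F_1,F_2,F_3)=\iint F_1(\alpha_1)F_2(\alpha_2)F_3(\alpha_3)\,e^{\frac i2\alpha_1\wedge\alpha_2}\,d\alpha_1d\alpha_2,\qquad \alpha_3=-\alpha_1-\alpha_2.
\]
By \eqref{weyl}, $T=\int G(\alpha)F_3(-\alpha)d\alpha$, where $\rho(G)=\rho(F_2)\rho(F_1)$. The norm of $\HS$ is submultiplicative, so
\begin{equation}\label{T}
|T(F_1,F_2,F_3)|\le\sqrt{2\pi}\,\|F_1\|_{L^2}\|F_2\|_{L^2}\|F_3\|_{L^2}.
\end{equation}
Write $\sigma_j=\sigma(\alpha_j)$, and let $T_<$ be the same integral restricted to $\{\sigma_1<\sigma_2\}$. The next lemma is the key estimate.

\begin{lemma}\label{key}
We have $|T_<(F_1,F_2,F_3)|\lesssim\|F_1\|_{L^2}\|F_2\|_{L^2}\|F_3\|_{L^2}$.
\end{lemma}

\begin{proof}
We may assume that $\|F_j\|_{L^2}\le1$ and that each $F_j$ is supported in one of the half-planes $\{p>0\}$, $\{p<0\}$. If the three half-planes are the same, the integral vanishes. Otherwise two indices $a,b$ correspond to the same half-plane, and we call $c$ the third one. From $\sum p_j=\sum p_j\sigma_j=0$ we get
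\[
\sigma_c=\frac{p_a\sigma_a+p_b\sigma_b}{p_a+p_b},
\]
which is a strict convex combination. Thus either $\sigma_a<\sigma_c<\sigma_b$, or $\sigma_b<\sigma_c<\sigma_a$, or the three numbers are equal. After exchanging the names $a$ and $b$ if necessary, the condition $\sigma_1<\sigma_2$ is equivalent to $\sigma_a<\sigma_b$.

Define a measure on $\R$ by
\[
\mu(I)=\sum_{j=1}^3\int_{\sigma\in I}|F_j|^2\,d\alpha+\int_I\frac{dy}{\pi(1+y^2)}.
\]
It has no atoms, it is positive on open intervals, and $\mu(\R)\le4$. Starting from $\R$, divide each interval $I$ into a left part $I_-$ and a right part $I_+$ of equal measure. The $m$-th generation consists of $2^m$ disjoint intervals of measure at most $2^{2-m}$.

The set $\{\sigma_a<\sigma_b\}$ is the disjoint union of the rectangles $I_-\times I_+$, over all the intervals $I$ of all generations. On such a rectangle we also have $\sigma_c\in I$, by convexity. The contribution of $I$ is therefore the unrestricted form $T$, evaluated on $\mathbf 1_{\sigma\in I_-}F_a$, $\mathbf 1_{\sigma\in I_+}F_b$ and $\mathbf 1_{\sigma\in I}F_c$. By \eqref{T},
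\[
|T_<|\le\sqrt{2\pi}\sum_I\mu(I)^{3/2}\le\sqrt{2\pi}\sum_{m\ge0}2^m\,2^{\frac32(2-m)}<\infty .\qedhere
\]
\end{proof}

\subsection{The terms of higher order}

\begin{proposition}\label{dyson}
There is an absolute constant $C$ such that, for all $u\in\mathcal N$, all $n\ge1$ and all intervals $I$,
\[
\|D_n(u;I)\|_{\HS}\le C^n\omega(I)^{n/2}.
\]
\end{proposition}

\begin{proof}
Fix $u$, and let $c_n\in[0,\infty]$ be the least constant such that $\|D_n(u;I)\|_{\HS}\le c_n\omega(I)^{n/2}$ for all $I$. By \eqref{Fu}, $c_1\le1$. With $F=\mathbf 1_{\sigma\in I}F_u$, we have $D_2(u;I)=\rho(G)$, where
\[
G(\alpha)=\int F(\alpha_1)F(\alpha_2)e^{\frac i2\alpha_1\wedge\alpha_2}\mathbf 1_{\sigma_1<\sigma_2}\,d\alpha_1,\qquad\alpha_2=\alpha-\alpha_1.
\]
Lemma \ref{key} and duality give $\|G\|_{L^2}\lesssim\|F\|^2_{L^2}$. Hence $c_2\le2C_0^2$ for an absolute constant $C_0\ge1$.

Let $n\ge3$, and assume that $c_1,\dots,c_{n-1}$ are finite. We omit $u$ from the notation. If an interval $J$ is divided into a left part $J_-$ and a right part $J_+$, then
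\[
D_n(J)=D_n(J_-)+D_n(J_+)+\sum_{j=1}^{n-1}D_{n-j}(J_+)D_j(J_-).
\]
Bisect $I$ repeatedly with respect to $\omega$, and let $\mathcal D_m$ be the $m$-th generation. Then
\[
\|D_n(I)\|_{\HS}\le\sum_{J\in\mathcal D_m}\|D_n(J)\|_{\HS}+\omega(I)^{n/2}\sum_{r=1}^m2^{r-1-rn/2}\sum_{j=1}^{n-1}c_jc_{n-j}.
\]
The sum over $r$ is at most $(2^{n/2}-2)^{-1}\le2$. Since $D_n(J)=\int_JA_u(y)D_{n-1}(J\cap(-\infty,y))dy$, the first sum is at most
\[
c_{n-1}\big(2^{-m}\omega(I)\big)^{(n-1)/2}\|u\|_{L^1_yL^\infty_x},
\]
which tends to $0$ as $m\to\infty$. Thus $c_n\le2\sum_{j=1}^{n-1}c_jc_{n-j}$. By induction $c_n\le2^{n-1}C_0^n\kappa_{n-1}$, where $\kappa_n\le4^n$ are the Catalan numbers.
\end{proof}

\subsection{The change of unknown}

\begin{proposition}\label{Phi}
There exist a ball $B\subset\cH$ centered at $0$ and an analytic map $\Phi:B\to\cH$ such that:
\begin{enumerate}
\item[(i)] $\Phi(0)=0$ and $d\Phi(0)=\mathrm{Id}$;
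\item[(ii)] $\Phi(\tau_hu)=\tau_h\Phi(u)$ for all $h\in\R$;
\item[(iii)] if $u\in B$ and $\hat u$ has compact support in $\{\xi\ne0\}$, then $L\Phi(u)\in\cH$ and
\begin{equation}\label{conj}
L\Phi(u)=d\Phi(u)\big[Lu-3\px(u^2)\big].
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{dyson} and polarization, $D_n$ extends to $\cH_{\mathbb C}$ as the diagonal of a symmetric $n$-linear map into $\HS$, of norm at most $(eC)^n$. Hence
\[
S(u)-1=\sum_{n\ge1}i^nD_n(u)
\]
is holomorphic near $0$ with values in $\HS$. For small real $u$ we define
\[
\Phi(u)=\operatorname{Re}\,\cA^{-1}\big(-i(S(u)-1)\big).
\]
Property (i) is clear. Property (ii) holds because $D_n(\tau_hu)=\tau_hD_n(u)\tau_{-h}$ for all $n\ge1$.

To prove (iii), suppose first that $\hat u\in C_0^\infty(\{\xi\ne0\})$. Then $K=Lu-3\px(u^2)$ belongs to $\mathcal N$. Consider the Lax pair
\[
H=\px^2+u,\qquad \cM=-4\px^3-6u\px-3u_x+3i(\px^{-1}u_y),
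\]
which are differential operators in $x$ depending on $y$. A direct computation gives
\begin{align*}
[\cM,H]&=-u_{xxx}-6uu_x-6iu_y\px-3iu_{xy},\\
\partial_y\cM&=-6u_y\px-3u_{xy}+3i(\px^{-1}u_{yy}).
\end{align*}
Thus $\partial_y\cM+i[\cM,H]=iK$. For $\cM_1(y)=e^{-iy\px^2}\cM(y)e^{iy\px^2}$, this reads
\begin{equation}\label{lax}
\partial_y\cM_1+i[\cM_1,A_u]=iA_K .
\end{equation}

Let $V(y,y')$ solve $\partial_yV=iA_u(y)V$ with $V(y',y')=1$. The norm of $A_u(y)$ on each $H^m(\R)$ is integrable in $y$. Hence $V$ is bounded on these spaces, it has limits as $y,y'\to\pm\infty$, and $S(u)=V(\infty,-\infty)$. For $f\in H^\infty(\R)$, \eqref{lax} gives
\[
\frac d{dy}\,V(\infty,y)\cM_1(y)V(y,-\infty)f=iV(\infty,y)A_K(y)V(y,-\infty)f.
\]
By variation of constants, the integral over $\R$ of the right-hand side is $dS(u)[K]f$. Moreover $\cM_1(y)\to-4\px^3$ in $\mathcal L(H^3,L^2)$ as $y\to\pm\infty$. Therefore
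\[
dS(u)[K]f=-4[\px^3,S(u)-1]f .
\]
This means that the kernel of $dS(u)[K]$ is $4i(k^3-l^3)$ times the kernel of $S(u)-1$. We apply $-i\cA^{-1}$, use \eqref{sym} and take real parts. Since $L$ is a real operator, we obtain \eqref{conj}.

In the general case, approximate $\hat u$ in $L^2$ by smooth functions supported in a fixed compact subset of $\{\xi\ne0\}$. Then $u$ and $K$ are approximated in $\cH$, and (iii) follows because $L$ is closed on $\cH$.
\end{proof}

From now on we only use properties (i)--(iii). We shrink $B$ so that $\Phi$ is injective on $B$, with bounded derivatives up to order three. By (i), $\Phi$ has an analytic inverse $\Psi:B'\to B$ on a ball $B'$ centered at $0$. We take $B'$ so small that the Taylor series of $\Psi$ converges on a larger ball. The set $\Psi(B')$ is open, and $\Psi$ commutes with $\tau_h$. Differentiating in $h$, we get
\begin{equation}\label{dx}
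\begin{gathered}
\px\Phi(w)=d\Phi(w)w_x,\qquad \px\Psi(z)=d\Psi(z)z_x,\\
\px^2\Phi(w)=d\Phi(w)w_{xx}+d^2\Phi(w)[w_x,w_x],
\end{gathered}
\end{equation}
whenever the derivatives of $w$ or $z$ on the right belong to $\cH$.

\begin{lemma}\label{chain}
Let $\nu\in\{0,1\}$ and $F\in L^1(0,T;\cH)$. Let $w\in C([0,T];B)$ satisfy $\nu w_x\in L^2(0,T;\cH)$, $w,w_x\in L^4_T$ and
\[
\partial_tw=Lw+\nu w_{xx}-3\px(w^2)+F.
\]
Then $z=\Phi(w)$ satisfies
\begin{equation}\label{zeq}
\partial_tz=Lz+\nu z_{xx}-\nu\,d^2\Phi(w)[w_x,w_x]+d\Phi(w)F .
\end{equation}
\end{lemma}

\begin{proof}
Since $\|\px g\|_{\cH}\le\|g\|_{H^{1,0}}$, we have
\begin{equation}\label{prod}
\|\px(ab)\|_{L^2(0,T;\cH)}\lesssim\big(\|a\|_{L^4_T}+\|a_x\|_{L^4_T}\big)\big(\|b\|_{L^4_T}+\|b_x\|_{L^4_T}\big).
\end{equation}
Let $\chi\in C_0^\infty(\R)$ be even, with $0\le\chi\le1$ and $\chi=1$ near $0$. Put
\[
J_\epsilon=\chi(\epsilon D_x)\chi(\epsilon D_y)\big(1-\chi(D_x/\epsilon)\big).
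\]
These operators are contractions on $\cH$, are uniformly bounded on $L^4$, and tend strongly to the identity on both spaces as $\epsilon\to0$.

The function $w^\epsilon=J_\epsilon w$ belongs to $W^{1,1}(0,T;\cH)$, takes its values in $B$, and has compact Fourier support in $\{\xi\neq0\}$. By the chain rule, \eqref{conj} and \eqref{dx}, $\Phi(w^\epsilon)$ is a strong solution of \eqref{zeq}, with $w$ replaced by $w^\epsilon$ and $F$ replaced by
\[
F^\epsilon=J_\epsilon F+3\px\big((w^\epsilon)^2-J_\epsilon(w^2)\big).
\]
By \eqref{prod}, $F^\epsilon\to F$ in $L^1(0,T;\cH)$. Also $w^\epsilon\to w$ in $C([0,T];\cH)$ and $\nu w^\epsilon_x\to\nu w_x$ in $L^2(0,T;\cH)$. We can thus pass to the limit in Duhamel's formula.
\end{proof}

\section{Proof of Theorem \ref{Th1}}\label{Well}

\subsection{Existence result}

Let $\delta>0$ be a small absolute constant, such that in particular $5\delta$ is less than the radius of $B'$. Fix $\phi_0\in H^{-1/2,0}$. As in \cite{HHK}, we separate a small high frequency part. Let $\Pi$ be the projection on $\{|\xi|>\Lambda\}$, with $\Lambda\ge1$. If $\Lambda$ is large, there is a bounded open neighborhood $\cO$ of $\phi_0$ in $H^{-1/2,0}$ such that
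\[
\Pi\phi\in\Psi(B'),\qquad \|\Phi(\Pi\phi)\|_{\cH}<\delta\qquad\text{for all }\phi\in\cO.
\]
We write $C_\cO$ for constants depending on $\Lambda$ and $\cO$, and we take $T\le1$.

For $\phi\in\cO$ let $v=W(t)(1-\Pi)\phi$. Then $u=v+w$ solves \eqref{eq} if
\begin{equation}\label{weq}
\partial_tw=Lw+w_{xx}-3\px(w^2)+F,\qquad F=-3\px(2vw+v^2),
\end{equation}
with $w(0)=\Pi\phi$. Interpolation between $L^2$ and $H^{1,0}$ gives
\[
\|\px(vg)\|_{\cH}\le\|vg\|_{H^{1/2,0}}\lesssim(\|v\|_{L^\infty}+\|v_x\|_{L^\infty})\|g\|_{H^{1/2,0}}.
\]
By \eqref{free2} and H\"older's inequality in time,
\begin{equation}\label{low}
\|\px(vg)\|_{L^1(0,T;\cH)}\le C_\cO T^{1/4}\|g\|_{X_T}.
\end{equation}
We also have $\|v\|_{X_T}\le C_\cO$.

For $\|z\|_{Z_T}<5\delta$, set $w=\Psi(z)$, let $F$ be as in \eqref{weq}, and define
\[
\mathcal T(\phi,z)=W\Phi(\Pi\phi)+\cI\Big(-d^2\Phi(w)[w_x,w_x]+d\Phi(w)F\Big).
\]
The maps $z\mapsto\Psi(z)$, $d\Psi(z)$, $d\Phi(\Psi(z))$ and $d^2\Phi(\Psi(z))$ act analytically on continuous functions of time, for the supremum norm. Since $w_x=d\Psi(z)z_x$, the map $z\mapsto w$ is analytic from the ball of $Z_T$ into $Z_T$, with bounded derivative, and $\|w\|_{Z_T}\lesssim\|z\|_{Z_T}$. Moreover
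\[
\|d^2\Phi(w)[w_x,w_x]\|_{L^1(0,T;\cH)}\lesssim\|w_x\|^2_{L^2(0,T;\cH)}\lesssim\delta^2 .
\]
By \eqref{free1}, \eqref{for1} and \eqref{low}, $\mathcal T$ is analytic in $(\phi,z)$ with values in $Z_T$, and
\begin{align*}
\|\mathcal T(\phi,z)\|_{Z_T}&\le2\delta+C\delta^2+C_\cO T^{1/4},\\
\|d_z\mathcal T(\phi,z)\|_{\mathcal L(Z_T)}&\le C\delta+C_\cO T^{1/4}.
\end{align*}
We choose $\delta$, and then $T=T(\cO)$, so that these quantities are at most $3\delta$ and $\frac12$. Then $\mathcal T(\phi,\cdot)$ has a unique fixed point $z$ in the ball of radius $5\delta$, and $\|z\|_{Z_T}\le3\delta$. The same holds on every shorter interval. By the implicit function theorem,
\[
\mathcal R(\phi)=v+\Psi(z)
\]
is an analytic map from $\cO$ to $X_T$, and $\mathcal R(\phi)(0)=\phi$.

We claim that
\begin{equation}\label{ident}
\mathcal R(\phi)=\Gamma(\phi)\quad\text{on }[0,T],\qquad\text{for }\phi\in\cO\cap L^2.
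\end{equation}
By continuity, it suffices to treat $\phi\in\cO\cap H^{1,0}$. Let $u=\Gamma(\phi)$ and $w=u-v$. By Propositions \ref{free} and \ref{L2}, the functions $u$, $w$ and their first $x$-derivatives belong to $L^4_T$. Since $w=W\Pi\phi-3\cI\px(u^2)$, \eqref{prod} shows that $w\in Z_T$.

Consider the set of $T'\in(0,T]$ such that $w([0,T'])\subset\Psi(B')$ and $\|\Phi(w)\|_{Z_{T'}}<5\delta$. It is nonempty and open in $(0,T]$. For $T'$ in this set, Lemma \ref{chain} shows that $\Phi(w)$ is a fixed point of $\mathcal T(\phi,\cdot)$ on $[0,T']$. Hence $w=\Psi(z)$ on $[0,T']$. As $\|z\|_{Z_T}\le3\delta$, the set is also closed. This proves \eqref{ident}.

Now let $\phi\in\cO$ and $u=\mathcal R(\phi)$. Take $\phi_n\in\cO\cap L^2$ tending to $\phi$, and let $u_n=\Gamma(\phi_n)$. Then $u_n\to u$ in $X_T$, so $u_n^2\to u^2$ in $L^1_T$. Hence $u$ satisfies \eqref{Duh} with $t_0=0$, in $H^{-3}(\R^2)$. Along a subsequence, $u_n(t_0)\to u(t_0)$ in $L^2$ for almost every $t_0$. For these $t_0$, Proposition \ref{L2} gives
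\begin{equation}\label{restart}
u(t)=\Gamma(u(t_0))(t-t_0),\qquad t_0\le t\le T.
\end{equation}
Thus $u$ is a solution in the sense of Definition \ref{sol}.

\subsection{Uniqueness}

Let $u'$ be a solution on an interval $[0,T']$ with $u'(0)=\phi\in\cO$, and let $0<t_0<t_1<T'$. The function $(u')^2$ is square integrable on $(t_0,T')\times\R^2$, and $W(t)$ maps $H^{-1/2,0}$ into $H^{1,0}$ for $t>0$. By \eqref{Duh} and the last statement of Proposition \ref{forcing}, $u'(t_1+\cdot)\in E_{T'-t_1}$. Proposition \ref{L2} then gives
\[
u'(t_1+\cdot)=\Gamma(u'(t_1))\qquad\text{for every }t_1\in(0,T').
\]
For small $t_1$ we have $u'(t_1)\in\cO\cap L^2$, so the right-hand side equals $\mathcal R(u'(t_1))$ on $[0,T]$, by \eqref{ident}. Letting $t_1\to0$, we obtain $u'=\mathcal R(\phi)$ near $t=0$. The last display then determines $u'$ on all of $[0,T']$.

\subsection{Global existence}

Formula \eqref{restart} extends $u$ to a global solution. If $u(t_0)\in H^{m,0}$, Proposition \ref{L2} shows that $u\in C([t_0,\infty);H^{m,0})$, and that $u(t)\in H^{m+1,0}$ for almost every $t>t_0$. By induction, $u\in C((0,\infty);H^{m,0})$ for all $m$.

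Finally, fix $T_1>0$. The set $u([0,T_1])$ is compact in $H^{-1/2,0}$, so it is covered by finitely many of the open sets $\cO$. Divide $[0,T_1]$ into intervals shorter than all the corresponding times $T(\cO)$. By uniqueness, the solution with datum close to $\phi$ is obtained on these intervals by composing finitely many of the analytic maps $\mathcal R$. The flow map is therefore analytic with values in $X_{T_1}$. \qed

\section{Proof of Theorem \ref{Th2}}\label{Ill}

Let $\gamma=-s-\frac12>0$. We first construct a solution whose $H^{s,0}$ norm grows by a large factor. We then add many distant copies of it.

\begin{lemma}\label{growth}
For all large $M$ there exist $g_M\in H^\infty(\R^2)$ and $t_M\sim M^{-4}$ such that
\[
\|g_M\|_{H^{s,0}}\lesssim M^{-2\gamma},\qquad \|\Gamma(g_M)(t_M)\|_{H^{s,0}}\gtrsim M^{-\gamma}.
\]
\end{lemma}

\begin{proof}
We use resonant boxes of the type introduced in \cite{MST}. Let $N=M^2$ and
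\[
Q=[N,N+2M]\times[N^2,N^2+2M^2],\qquad R=[M/2,M]\times[0,M^2].
\]
Define $f$ by $\hat f=M^{-1/2}(\mathbf 1_Q+\mathbf 1_{-Q})$. Then $f$ is real, $\|f\|_{H^{-1/2,0}}\sim1$ and $\|f\|_{H^{s,0}}\sim M^{-2\gamma}$.

By Theorem \ref{Th1}, the flow map is analytic at the origin of $H^{-1/2,0}$. Its first Taylor terms at $f$ can be computed in $E_1$, by Proposition \ref{L2}. Hence, for small $\epsilon$ and uniformly in $M$,
\begin{equation}\label{taylor}
\|\Gamma(\epsilon f)-\epsilon Wf-\epsilon^2u_2\|_{X_1}\lesssim\epsilon^3,\qquad u_2=-3\cI\px\big((Wf)^2\big).
\end{equation}
For $\zeta=(\xi,\eta)\in R$, the only contributions to $\hat u_2$ come from one frequency in $Q$ and one in $-Q$. Since $P$ is odd,
\[
\hat u_2(t,\zeta)=-\frac{6i\xi}{(2\pi)^2M}\int_0^t\int_{Q\cap(Q+\zeta)}e^{\Theta}\,d\zeta_1\,dt',
\]
where $\zeta_1=(\xi_1,\eta_1)$ and
\[
\Theta=(t-t')\big(iP(\zeta)-\xi^2\big)+t'\big(iP(\zeta_1)-iP(\zeta_1-\zeta)-\xi_1^2-(\xi_1-\xi)^2\big).
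\]
On $Q$ we have $|\partial_\xi P|=3|\xi^4-\eta^2|/\xi^2\lesssim NM$ and $|\partial_\eta P|\lesssim N$. Thus $P$ varies by $O(NM^2)=O(N^2)$ on $Q$. On $R$ we have $|P|\lesssim M^3$. Consequently $|\Theta|\lesssim N^2t$.

Take $t_M=cN^{-2}$, with a small absolute constant $c$, so that $\operatorname{Re}e^\Theta\ge\frac12$. The set $Q\cap(Q+\zeta)$ has measure at least $M^3$. Hence $|\hat u_2(t_M,\zeta)|\gtrsim M^{-1}$ on $R$. If $\Pi_R$ denotes the Fourier projection on $R$, we get
\[
\|\Pi_Ru_2(t_M)\|_{H^{-1/2,0}}\gtrsim M^{-1}M^{3/2}M^{-1/2}=1 .
\]
Since $\Pi_RWf=0$, \eqref{taylor} allows us to fix $\epsilon$, independent of $M$, such that $g_M=\epsilon f$ satisfies $\|\Pi_R\Gamma(g_M)(t_M)\|_{H^{-1/2,0}}\gtrsim1$. We conclude by noting that $\langle\xi\rangle^s\sim M^{-\gamma}\langle\xi\rangle^{-1/2}$ on $R$.
\end{proof}

\begin{lemma}\label{super}
If $\phi,g\in L^2$, then $\|\Gamma(\phi+\tau_hg)-\Gamma(\phi)-\tau_h\Gamma(g)\|_{E_1}\to0$ as $h\to\infty$.
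\end{lemma}

\begin{proof}
Let $a=\Gamma(\phi)$, $b=\tau_h\Gamma(g)$ and $u=\Gamma(\phi+\tau_hg)$. These functions are bounded in $E_1$, uniformly in $h$. The difference $r=u-a-b$ satisfies
\[
r=-3\cI\px\big((u+a+b)r\big)-6\cI\px(ab).
\]
By \eqref{stab}, $\|r\|_{E_1}\lesssim\|a_xb\|_{L^{4/3}_1}+\|ab_x\|_{L^{4/3}_1}$. Each of these products consists of an $L^2$ function and an $L^4$ function, one fixed and the other translated by $h$. Approximating both by compactly supported functions, we see that the products tend to $0$ in $L^{4/3}_1$.
\end{proof}

We return to the proof of the theorem. By density and a diagonal argument, we may assume that $\phi\in H^\infty(\R^2)$. Let $n_M=\lceil M^{3\gamma}\rceil$ and
\[
\phi_M=\phi+\sum_{j=1}^{n_M}\tau_{h_j}g_M,
\]
where $h_1,h_2,\dots$ are chosen successively large enough. By Lemma \ref{super}, we can arrange that
\[
\Big\|\Gamma(\phi_M)-\Gamma(\phi)-\sum_j\tau_{h_j}\Gamma(g_M)\Big\|_{E_1}\le1.
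\]
The translates of a fixed function tend weakly to $0$ in $H^{s,0}$. So we can arrange at the same time that
\[
\Big\|\sum_j\tau_{h_j}G\Big\|_{H^{s,0}}\sim n_M^{1/2}\|G\|_{H^{s,0}}\qquad\text{for }G=g_M\text{ and }G=\Gamma(g_M)(t_M).
\]
Lemma \ref{growth} then gives
\[
\|\phi_M-\phi\|_{H^{s,0}}\lesssim M^{-\gamma/2},\qquad
\|\Gamma(\phi_M)(t_M)\|_{H^{s,0}}\ge c'M^{\gamma/2}-\|\phi\|_{L^2}-1,
\]
with $c'>0$ independent of $M$. We conclude by letting $M\to\infty$. \qed

\section{Proof of Theorem \ref{Th3}}\label{Other}

\subsection{The KPI equation}

Choose $B_0\subset\Psi(B')$ and set
\[
\Gamma_0(\phi)(t)=\Psi\big(U(t)\Phi(\phi)\big).
\]
Since $U(t)$ is an isometry of $\cH$, this is an analytic map from $B_0$ to $C_b(\R_+;\cH)$. Let $u$ be a solution as in the statement. By \eqref{prod}, $u\in C([0,T];\cH)$. As long as $u$ stays in the open set $\Psi(B')$, Lemma \ref{chain} with $\nu=0$ and $F=0$ gives $\Phi(u(t))=U(t)\Phi(\phi)$, that is, $u=\Gamma_0(\phi)$. Since $\Gamma_0(\phi)$ never leaves $\Psi(B')$, this identity holds on $[0,T]$ by continuity.

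\subsection{The KPBII equation}

Now let $L=-\px^3-3\px^{-1}\partial_y^2$. Section \ref{Lin}, Lemma \ref{chain} and Section \ref{Well} are unchanged, provided that Proposition \ref{Phi} holds for this operator.

We use \cite[Theorem 1.1 and Corollary 1.3]{HHK}. For small $\phi\in\cH$, the KPII equation has a global solution $u$, which is unique in a translation invariant space embedded in $C_b(\R_+;\cH)$. It depends analytically on $\phi$, and its linear part is $U(t)\phi$. The limit $\Phi(\phi)=\lim_{t\to+\infty}U(-t)u(t)$ exists in $\cH$ and is analytic in $\phi$. This gives (i). Uniqueness gives (ii), and also
\begin{equation}\label{wave}
\Phi(u(t))=U(t)\Phi(\phi)\qquad\text{for small }t\ge0.
\end{equation}

Suppose that $\hat\phi$ has compact support in $\{\xi\ne0\}$. The translates of $\phi$ in $x$ and $y$ depend smoothly on the translation parameters, so all the space derivatives of $u$ belong to $C_b(\R_+;\cH)$. Hence $\px(u^2)$ is continuous with values in $\cH$. By Duhamel's formula, $u$ is differentiable in $\cH$ at $t=0$, with derivative $L\phi-3\px(\phi^2)$. Differentiating \eqref{wave} at $t=0$ gives (iii). \qed

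\end{document}
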